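\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\K}{\mathbb K}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{trm}{Theorem}[section]
\newtheorem{pro}[trm]{Proposition}
\newtheorem{lmm}[trm]{Lemma}
\newtheorem{cor}[trm]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Bulk and edge universality for radial random walks\\ on matrix groups of high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X_1,\ldots,X_n$ be independent real, complex or quaternionic $p\times p$ matrices with right unitarily invariant laws and prescribed singular values. We study the singular values of $X_n\cdots X_1$ near an arbitrary index $j$ for large $n$ and $p$. Each factor contributes an explicit time increment $\tau_k$. Assuming only that these increments are small, we obtain two limit theorems. For $\sum\tau_k\to\infty$ the logarithmic singular values have independent normal fluctuations. For $\sum\tau_k\to t\in\,]0,\infty[$ they have the local statistics of Brownian motion on $GL_p$ at time $t$, in the bulk and at both edges. This answers questions of Ahn, who treated the upper edge for complex matrices with bounded condition numbers. The second theorem follows from a coupling with polynomially small error, which also gives universality in a range $p^{1-c}\le n\ll p$.
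\end{abstract}

\section{Introduction}

We consider the following problem. Let $\K$ be $\mathbb R$, $\mathbb C$ or the quaternions, of real dimension $\beta=1,2,4$. Call a random $p\times p$ matrix $X$ over $\K$ \emph{radial} if $XU$ has the law of $X$ for every unitary $U$. Let $X_1,\ldots,X_n$ be independent and radial, and suppose that the eigenvalues of $A_k:=X_k^*X_k$ are not random. (If they are, our results apply conditionally on them.) The product
\[ Y:=X_n\cdots X_1 \]
is a radial random walk. We ask for the joint law of the eigenvalues $\lambda_1(Y^*Y)\ge\ldots\ge\lambda_p(Y^*Y)$ near a given index $j$, when $n$ and $p$ are both large.

Two objects enter the answer. Let $d_i(A)$ be the $i$-th \emph{pivot} of $A$, that is, the quotient of its leading principal minors of orders $i$ and $i-1$. As in Newman's formula for Lyapunov exponents \cite{New}, put
\[ \mu_i:=\sum_{k=1}^n\E\log d_i(A_k). \]
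Next, let $H(t)$ be the Brownian motion on Hermitian $p\times p$ matrices for which $\re\tr(KH(t))$ has variance $\frac{2t}\beta\tr K^2$ for Hermitian $K$. Let $T$ solve the Stratonovich equation $dT=\frac12(\circ\, dH)T$ with $T(0)=\mathbf 1$. Then $B^p(t):=T(t)^*T(t)$ is Brownian motion on the cone $\Pi_p$ of positive definite matrices. We shall see in Corollary \ref{limit} that the variables
\begin{equation}\label{Lambda}
 \log\Bigl(\frac ab\,\lambda_{a+l}\bigl(B^{a+b}(t)\bigr)\Bigr)-\frac{(b-a+1)t}2,\qquad -a<l\le b,
\end{equation}
converge in finite-dimensional distributions when $a$, $b$ or both tend to infinity. We write $(\Lambda^{a,b}_l(t))_l$ for the limit. Thus $\Lambda^{\infty,\infty}$ is the bulk process, and $\Lambda^{a,\infty}$, $\Lambda^{\infty,b}$ are the edge processes.

\begin{trm}\label{main0}
Let $\nu$ be a probability measure on $[0,\infty[$ which is not a point mass, and let $0<x<1-\nu(\{0\})$. Define $s>0$ and $\sigma^2>0$ by
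\[ \int\frac{\lambda}{\lambda+s}\,d\nu(\lambda)=x,\qquad
 \sigma^2=\Bigl(\int\frac{\lambda s}{(\lambda+s)^2}\,d\nu(\lambda)\Bigr)^{-1}-\frac1{x(1-x)}. \]
Let $p=p_n\to\infty$ and $j=j_n$ with $j/p\to x$. Assume that $A_1,\ldots,A_n$ have a common spectrum whose empirical measure tends weakly to $\nu$. Put $\xi_l:=\log\bigl(j\lambda_{j+l}(Y^*Y)/(p-j)\bigr)$.
\begin{itemize}
\item[(1)] If $n/p_n\to\infty$, then the variables $(\xi_l-\mu_{j+l})\sqrt{p_n/n}$, $l\in\mathbb Z$, tend to independent $\mathcal N(0,2\sigma^2/\beta)$ variables.
\item[(2)] If $n/p_n\to c\in\,]0,\infty[$, then $(\xi_l-\mu_j)_{l\in\mathbb Z}$ tends to $\Lambda^{\infty,\infty}(c\sigma^2)$.
\end{itemize}
Both statements refer to finite-dimensional distributions.
\end{trm}

For complex Gaussian factors, the transition at $n\asymp p$ was found by Akemann, Burda and Kieburg \cite{ABK} and by Liu, Wang and Wang \cite{LWW}, using determinantal formulas. The closest earlier result is due to Ahn \cite{Ahn}. He proved universality of the \emph{largest} singular values, jointly at several times, for \emph{complex} radial factors whose singular values lie with high probability in a fixed compact subset of $]0,\infty[$. His proof uses the explicit form of the spherical functions for $\beta=2$. In \cite[Section 1]{Ahn} he asks whether universality holds in the bulk, and he predicts it for real and quaternionic factors. He also expects that the lower bound on the singular values can be dropped and that equally spaced limits appear for $n\gg p$. We settle these four points.

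Related results include global fluctuations \cite{GS}, tightness at the edge for $\beta$-Jacobi products \cite{AhnJ}, and Lyapunov exponents of truncated unitary matrices \cite{AVP}. For $\beta=2$ the limit processes are studied in \cite{Joh,JO,Ahn,AM}.

Part (2) of Theorem \ref{main0} is a consequence of a non-asymptotic result for arbitrary spectra and arbitrary $j$. Let $A$ be positive semidefinite of rank greater than $j\ge1$, with eigenvalues $\lambda_1,\ldots,\lambda_p$. Let $s>0$ solve $\sum_i\lambda_i/(\lambda_i+s)=j$, and set
\begin{equation}\label{tau}
 \rho_j(A):=\frac{js}{p-j},\qquad
 \tau_j(A):=\Bigl(\sum_{i=1}^p\frac{\lambda_is}{(\lambda_i+s)^2}\Bigr)^{-1}-\frac1j-\frac1{p-j}.
\end{equation}
By concavity $\tau_j(A)\ge0$, with equality only for scalar $A$. In terms of Voiculescu's $S$-transform of the spectral measure, $p\,\tau_j(A)$ is the derivative of $\log S(-x)$ at $x=j/p$. We put
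\begin{equation}\label{teps}
 t:=\sum_{k=1}^n\tau_j(A_k),\qquad \varepsilon:=\frac1p+\max_k\tau_j(A_k).
\end{equation}

\begin{trm}\label{main1}
There are absolute constants $c_0,C>0$ with the following property. Let $1\le j<p$, and let all $A_k$ have rank greater than $j$. If $1\le Q\le\varepsilon^{-c_0}$ and $1/Q\le t\le Q$, then $Y$ and $B^p(t)$ can be coupled so that, with probability at least $1-C/Q$,
\[ \Bigl|\log\lambda_i(Y^*Y)-\mu_j-\log\lambda_i(B^p(t))+\frac{(p+1-2j)t}2\Bigr|\le\frac CQ \]
for all $i\in\{1,\ldots,p\}$ with $|i-j|\le Q$.
\end{trm}

The factors may be singular, badly conditioned, or close to the identity. For instance, a projection of rank $p-1$ has $\tau_j=1/((p-j)(p-j-1))$, so the critical number of factors in the bulk is of order $p^2$. Smallness of the increments cannot be omitted, since for $n=1$ the spectrum is deterministic.

For $\varepsilon^{c_0/2}\le t\le1$ and $Q=\varepsilon^{-c_0}\to\infty$, the error is negligible against the bulk spacing $t$. In the setting of Theorem \ref{main0}, universality therefore extends to $p^{1-c_0/2}\le n\ll p$. For $\beta=2$ the comparison process is Dyson Brownian motion with equally spaced drifts \cite{JO}. Our $c_0$ is very small. We do not treat shorter products, and we do not identify the limit of $\Lambda(t)$ as $t\to0$.

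Our problem is a multiplicative analogue of the one in Grundmann's treatment \cite{Gr} of additive radial walks for $n/p\to c$. He studies the Gram matrix of $q$ columns as a random element of $\Pi_q$. He splits it into a part carried by the radial law and a Gaussian part whose covariance is dictated by invariance. We split the logarithm of a $q\times q$ Schur complement around the index $j$ into scalar and traceless parts. For $\beta=1$, the covariance of $H(1)$ is his tensor $\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}$. He computes moments, while we obtain a rate by a coupling. A diffusion limit for the Gram matrix of finitely many columns of a Gaussian product appears in \cite{LNR}.

Two further facts are needed: the Schur complement retains the eigenvalues near $j$, and it retains $\rho_j$ and $\tau_j$. At the upper edge, the idea of recovering eigenvalues from corners goes back to Olshanski and Vershik \cite{OV}. Our estimates follow a Stieltjes transform along approximate characteristics, as is done for Dyson Brownian motion in \cite{HL}.

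The paper is arranged as follows. Subsections \ref{sBlocks}--\ref{sSteps} introduce blocks, Brownian motion on the cone, and the removal of one dimension. Subsection \ref{sPivots} gives a priori bounds. The two facts just mentioned are proved in Subsections \ref{sTransfer} and \ref{sTime}. Section \ref{sMain} contains the general limit theorem and the proofs of the results above.

\section{Preliminaries}

Hermitian matrices carry the scalar product $\re\tr GH$ and the corresponding norm $|\cdot|$. The determinant of a Hermitian matrix is the product of its eigenvalues, also for $\beta=4$. A random Hermitian matrix is \emph{invariant} if unitary conjugation preserves its law. We write $\|\cdot\|_r$ for the $L^r$-norm, where $r\ge2$ is fixed. The constants $C$ and $L_0$, and those in $O(\cdot)$, depend at most on $r$. Only finitely many values of $r$ are used, and $L_0$ is taken sufficiently large.

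\subsection{Blocks and radial products}\label{sBlocks}

Write $B\in\Pi_m$ as $T^*T$, with $T$ upper triangular with positive diagonal. For an interval $I\subset\{1,\ldots,m\}$ let $T_I$ be the corresponding diagonal block of $T$. We call $B_I:=T_I^*T_I$ a \emph{block} of $B$. In particular $B_{\{i\}}=d_i(B)$.

If $I$ is an initial interval, $B_I$ is a principal submatrix of $B$. If $I$ is a final interval, $(B_I)^{-1}$ is a principal submatrix of $B^{-1}$. Every block arises by composing these operations. Hence $B\mapsto B_I$ is monotone and homogeneous, and it commutes with unitary conjugations acting on the coordinates in $I$. Blocks of invariant matrices are therefore invariant.

For independent invariant $B=T^*T$ and $B'$, define $B*B':=T^*B'T$. Its law does not change if $T$ is replaced by any $X$ independent of $B'$ with $X^*X=B$. Taking $X=B^{1/2}$ shows that $B*B'$ is invariant. Likewise, for invertible factors, $Y^*Y$ has the law of $A_1*\cdots*A_n$. Since diagonal blocks of triangular matrices multiply,
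\begin{equation}\label{mult}
 (A_1*\cdots*A_n)_I=(A_1)_I*\cdots*(A_n)_I,\qquad d_i(A_1*\cdots*A_n)=\prod_kd_i(A_k).
\end{equation}

For invariant $B,B'$ let $W(B,B')$ be the infimum of $\E\max_i|\log\lambda_i(B)-\log\lambda_i(B')|$ over all couplings.

\begin{lmm}\label{contract}
We have $W(B_I,B'_I)\le W(B,B')$ and
\[ W(B_1*B_2,B_1'*B_2')\le W(B_1,B_1')+W(B_2,B_2'). \]
\end{lmm}
\begin{proof}
Couple the spectra of $B$ and $B'$, and give both matrices the same independent Haar eigenbasis. Then $e^{-\eta}B\le B'\le e^\eta B$, where $\eta$ is the distance of the logarithmic spectra. This proves the first claim. The second follows in the same way, because the eigenvalues of $B_1^{1/2}B_2B_1^{1/2}$ equal those of $B_2^{1/2}B_1B_2^{1/2}$ and so are monotone in each factor.
\end{proof}

A \emph{marking} of $B\in\Pi_m$ is a pair of integers $a,b\ge1$ with $a+b=m$. For a marked matrix we write $\rho(B)=\rho_a(B)$, $\tau(B)=\tau_a(B)$ and
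\[ \xi_l(B):=\log\frac{a\lambda_{a+l}(B)}b\quad(-a<l\le b),\qquad
 F_B(\zeta):=\sum_l\frac1{1+e^{\xi_l(B)-\zeta}}-b\quad(|\im\zeta|<\pi). \]
On the real line $F_B$ is increasing and $|F_B''|\le F_B'$. Hence
\begin{equation}\label{density}
 \tfrac14\sum_le^{-|\xi_l(B)-u|}\le F_B'(u)\le C\bigl(F_B(u+1)-F_B(u-1)\bigr).
\end{equation}
For an integer $L\ge1$, put $a'=\min(a,L)$ and $b'=\min(b,L)$. We denote by $B_{[L]}$ the block on $\{a-a'+1,\ldots,a+b'\}$, marked by $(a',b')$.

\subsection{Brownian motion on the cone}

The matrix $B^p(t)$ is invariant, and $B^p(t+t')$ has the law of the radial product of independent copies of $B^p(t)$ and $B^p(t')$. By the product approximation of stochastic exponentials \cite[Chapter 4]{McK}, $B^p(t)$ is the limit in law of $e^{H_1}*\cdots*e^{H_N}$, where the $H_k$ are independent copies of $H(t/N)$. We have $B^p(t)=e^{\tr H(t)/p}B^p_\circ(t)$, where $B^p_\circ$ is driven by the traceless part $H_\circ$ of $H$.

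\begin{lmm}\label{BM}
If $I=\{k+1,\ldots,p-k'\}$, then $B^p(t)_I$ has the law of $e^{(k'-k)t/2}B^{p-k-k'}(t)$.
\end{lmm}
\begin{proof}
It\^o's formula gives $dB^p=T^*\,dH\,T+c_pB^p\,dt$, where $c_p=(p-1+2/\beta)/2$. Let $S$ be the leading $q\times q$ submatrix of $B^p$. The first $q$ columns of $T$ have the form $OS^{1/2}$ with $O^*O=\mathbf 1$. By L\'evy's characterization, $d\tilde H=O^*\,dH\,O$ defines a Hermitian Brownian motion of size $q$. Thus $dS=S^{1/2}\,d\tilde H\,S^{1/2}+c_pS\,dt$. The coefficients are smooth on the cone, so uniqueness in law and $c_p-c_q=(p-q)/2$ give the case $k=0$. Replacing $H$ by $-H$ turns $B^p$ into its inverse. This gives the case $k'=0$, and the general case follows by composition.
\end{proof}

Let $B^{a,b}(t):=e^{-(b-a+1)t/2}B^{a+b}(t)$, marked by $(a,b)$. Then $\xi_l(B^{a,b}(t))$ is the variable \eqref{Lambda}, and Lemma \ref{BM} yields
\begin{equation}\label{BMblock}
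 B^{a,b}(t)_{[L]}\overset d=B^{a',b'}(t),\qquad \log d_{a+l}(B^{a,b}(t))\sim\mathcal N(-lt,2t/\beta).
\end{equation}

\subsection{Removing one dimension}\label{sSteps}

A \emph{lower step} replaces $B\in\Pi_m$ by $\tilde B=B_{\{1,\ldots,m-1\}}$ and the marking by $(a,b-1)$. An \emph{upper step} replaces $B$ by $B_{\{2,\ldots,m\}}$ and the marking by $(a-1,b)$. After reversing the coordinates, an upper step is a lower step for $B^{-1}$ with marking $(b,a)$. This inversion replaces $F(\zeta)$ by $-F(-\zeta)$ and $\rho$ by $1/\rho$, and it preserves $\tau$. It will therefore suffice to estimate lower steps.

We pass from $B$ to $B_{[L]}$ by lower steps while $b>L$, and then by upper steps while $a>L$. If $B$ is invariant, the current matrix is invariant conditionally on all spectra seen so far, because conjugation on its coordinates preserves those spectra. Below, $b$ is to be read as $a$ in upper steps. Then $\sum b^{-2}\le C/L$ and $\sum b^{-3/2}\le C/\sqrt L$ along the chain.

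Let $B$ be invariant with fixed eigenvalues $\lambda_i$. The quotient $\det(s+\tilde B)/\det(s+B)$ is the last diagonal entry of $(s+B)^{-1}$. This gives the classical formula (see e.g.\ \cite{GM})
\begin{equation}\label{corner}
 \det(s+\tilde B)=\det(s+B)\,\frac{\sum_i\gamma_i/(s+\lambda_i)}{\sum_i\gamma_i},
\end{equation}
where the $\gamma_i$ are independent gamma variables with shape $\beta/2$ and mean $1$. It is an identity of polynomials in $s$. Put
\[ y_i:=\frac s{s+\lambda_i},\qquad z_i:=1-y_i,\qquad \av\phi:=\frac{\sum_i\gamma_iy_i\phi_i}{\sum_i\gamma_iy_i}. \]
Since $s\,\partial_sy_i=y_iz_i$, logarithmic differentiation gives
\begin{equation}\label{step}
 \sum_i\tilde y_i=\sum_iy_i-1+\av z.
\end{equation}

Rosenthal's inequality gives $\|\sum_i(\gamma_i-1)c_i\|_r\le C(\sum_i|c_i|^2)^{1/2}$. We also need negative moments.

\begin{lmm}\label{weights}
Let $v$ be a probability vector with entries at most $1/b$, where $b\ge1$, and let $P=\sum_i\gamma_iv_i$. Then $\|\log P\|_r\le C$. If $b\ge L_0$, then $\|P^{-1}-1\|_r\le Cb^{-1/2}$.
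\end{lmm}
\begin{proof}
By concavity of the logarithm, for $u>0$,
\[ \E e^{-uP}=\prod_i(1+2uv_i/\beta)^{-\beta/2}\le(1+2u/(\beta b))^{-\beta b/2}. \]
So the negative moments of $P$ are bounded by those of a gamma variable with shape $\beta b/2$ and mean $1$. Combine this with $\E P=1$ and $\|P-1\|_{2r}\le Cb^{-1/2}$.
\end{proof}

\subsection{Pivots and symmetric polynomials}\label{sPivots}

Let $e_k$ be the elementary symmetric polynomials in the eigenvalues of $B\in\Pi_m$. Set $g_k:=e_k/e_{k-1}$ and $G_k:=kg_k/(m-k+1)$. By Newton's inequalities, $g_k$ decreases in $k$. The numbers $1/G_k$ form the finite $S$-transform of \cite{AFPU}.

\begin{lmm}\label{pivot}
For every invariant $B$ and every $k$ we have $\|\log d_k(B)-\log G_k(B)\|_r\le C$.
\end{lmm}
\begin{proof}
Condition on the spectrum, and suppose that $b:=m-k\ge1$. Let $e_k^{(i)}$ be $e_k$ with $\lambda_i$ omitted. The vectors
\[ v_i=\frac{e_k^{(i)}}{b\,e_k},\qquad v_i'=\frac{e_{k-1}^{(i)}}{(b+1)e_{k-1}} \]
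are probability vectors with entries at most $1/b$. By \eqref{corner}, a lower step multiplies $G_k$ by $P/P'$, where $P=\sum\gamma_iv_i$ and $P'=\sum\gamma_iv_i'$. The inequality $e_k^{(i)}e_{k-2}^{(i)}\le(e_{k-1}^{(i)})^2$ gives $bv_i\le(b+1)v_i'$. Hence $\sum|v_i-v_i'|\le2/b$. Moreover,
\[ |\log(P/P')-(P-P')|\le|P-P'|\bigl(|1/P-1|+|1/P'-1|\bigr). \]
By Lemma \ref{weights}, the increment of $\log G_k$ has $L^r$-norm $O(1/b)$ and mean $O(b^{-3/2})$. For $b<L_0$ we use the first assertion of that lemma.

Perform lower steps until $m=k$, and then upper steps until only $d_k(B)$ remains. The same bounds hold for upper steps, since $G_k(B)=1/G_{m-k+1}(B^{-1})$. The conditional means are summable, and Burkholder's inequality bounds the sum of the centered increments.
\end{proof}

\begin{lmm}\label{apriori}
Let $Q\ge L_0$, $1/Q\le t\le Q$ and $B=B^{a,b}(t)$. With probability at least $1-C/Q$,
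\[ |F_B(u)|\le Q^5+2\quad\text{for }|u|\le3Q^3,\qquad |\xi_l(B)|\le2Q^3\quad\text{for }|l|\le Q. \]
\end{lmm}
\begin{proof}
The numbers $u_l:=\log(ag_{a+l}/b)$ decrease in $l$. By Lemma \ref{pivot} and \eqref{BMblock},
\[ \E|u_l+lt|\le C\bigl(\sqrt t+\log(2+|l|)\bigr). \]
Put $l_0=\lceil Q^5\rceil$. Markov's inequality at four indices shows that, with probability at least $1-C/Q$,
\[ |u_l|\le Q^3\ \ (|l|\le Q),\qquad u_{l_0}\le-Q^4/2,\qquad u_{-l_0}\ge Q^4/2, \]
as far as these indices exist.

A sum of independent Bernoulli variables with means $\lambda_i/(\lambda_i+s)$ equals $k$ with probability proportional to $e_ks^{-k}$. So $\#\{k:g_k>s\}$ is a mode. By Darroch's theorem \cite{Dar}, a mode of such a sum differs from its mean by at most $1$. For $s=be^u/a$ the mean is $a-F_B(u)$, and the first bound follows.

Next, $g_k\le\sum_{i\ge k}\lambda_i$, because the largest element of a $k$-subset is at least $k$. If $|l|\le Q$ and $\xi_l<-2Q^3$, then \eqref{density} gives
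\[ CQ^5\ge F_B'(-2Q^3)\ge\tfrac14e^{u_l+2Q^3}\ge\tfrac14e^{Q^3}, \]
which is false. The upper bound on $\xi_l$ follows likewise from $1/g_k\le\sum_{i\le k}1/\lambda_i$.
\end{proof}

\subsection{Eigenvalues of a matrix and of its blocks}\label{sTransfer}

The next result assumes nothing about the spectrum of $B$. Its only condition concerns the block.

\begin{pro}\label{transfer}
Let $B$ be invariant and marked, $L\ge L_0$, $K\ge8$ and $0<\delta\le1/2$. Put $S=B_{[L]}$. Outside an event of probability $C(K/\delta)^{24}L^{-1/2}$ the following holds: if $|F_S(-1)|+|F_S(1)|\le K$, then
\[ |\xi_l(B)-\xi_l(S)|\le2\delta\quad\text{for all $l$ with }|\xi_l(S)|\le1. \]
\end{pro}
\begin{proof}
Call $|F(-1)|+|F(1)|$ the \emph{load} of a marked matrix. Put $\eta=c\delta/K$, with a small absolute constant $c$, and
\[ \Gamma=K/\eta^3,\qquad \Omega=\{\zeta:|\re\zeta|\le2,\ |\im\zeta|\le\pi-\eta\}. \]

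\emph{One step.} Consider a lower step from a matrix of load at most $3K$. Regard $y_i,z_i$ as functions of $\zeta$ through $s=be^\zeta/a$. For $|\re\zeta|\le3$ and $|\im\zeta|\le\pi-\eta$ we have $|y_i(\zeta)|\le Cy_i(0)/\eta$ and $|z_i(\zeta)|\le Cz_i(0)/\eta$. By \eqref{density}, on this set
\[ |F|+|F''|+\sum|y_iz_i|\le C\Gamma,\qquad \sum|y_i|^2\le C\Gamma^2b. \]
Fix $\zeta\in\Omega$ and put $\zeta'=\zeta-\log\frac b{b-1}$. Evaluate $y_i,z_i$ at $\zeta'$, and let $Z=\sum\gamma_iy_i$. By \eqref{step}, $\tilde F(\zeta)=F(\zeta')+\av z$. As $F'=\sum y_iz_i$, Taylor's formula gives
\[ \tilde F(\zeta)-F(\zeta)=\frac1b\sum(\gamma_i-1)y_iz_i+\frac{b-Z}{bZ}\sum\gamma_iy_iz_i+O(\Gamma b^{-2}). \]
The first term is centered and has $L^2$-norm $O(\Gamma/b)$. Since $\E Z=b+F(\zeta')$, we have $\|Z-b\|_4\le C\Gamma\sqrt b$. So $|Z-b|>b/2$ has probability $O(\Gamma^4b^{-2})$. Off this event the second term has $L^1$-norm $O(\Gamma^2b^{-3/2})$.

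\emph{The chain.} Let $i_0$ be the first stage of the chain from $B$ to $S$ at which the load is at most $2K$. If there is none, there is nothing to prove. Stop the chain when the load next exceeds $3K$. For fixed $\zeta\in\Omega$, the one-step bounds and the inequalities of Doob and Markov show that
\[ \PP\bigl(F(\zeta)\text{ ever moves by more than $1/8$ from its value at stage }i_0\bigr)\le C\Gamma^4L^{-1/2} \]
for the stopped chain. Apply this to a grid in $\Omega$ which contains $\pm1$, has mesh a small multiple of $1/\Gamma$, and has $O(\Gamma^2)$ points. The exceptional probability is at most $C\Gamma^6L^{-1/2}\le C(K/\delta)^{24}L^{-1/2}$.

Off this event the load changes by at most $1/4$ after stage $i_0$, so the chain is not stopped. Suppose now that $S$ has load at most $K$. For real arguments $0\le\av z\le1$. Hence any step from load $R$ changes the load by at most $2+CR/b\le2+R/8$. If $i_0$ were not the initial stage, the load at $i_0$ would be at least $\frac74K-2\ge\frac32K$, which is impossible. So $B$ has load at most $2K$. Both $F_B$ and $F_S$ are then $C\Gamma$-Lipschitz on $\Omega$, and we obtain
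\begin{equation}\label{Fclose}
 \sup_\Omega|F_B-F_S|\le1/4 .
\end{equation}

\emph{Counting eigenvalues.} Put $\theta=\pi-\eta$ and $\psi(v)=\theta^{-1}\arg(1+e^{v+i\theta})\in\,]0,1[$. Then
\[ \Psi(u):=\frac1\theta\int_0^\theta\re F(u+i\varphi)\,d\varphi=\sum_l\psi(u-\xi_l)-b. \]
We have $\psi(v)+\psi(-v)=1$, and $\psi(v)\le C\eta e^v/\delta$ for $v\le-\delta$. Let $\mathsf n(u)=\#\{l:\xi_l\le u\}-b$. By \eqref{density} and the choice of $\eta$, both $B$ and $S$ satisfy
\[ \mathsf n(u-\delta)-\tfrac14\le\Psi(u)\le\mathsf n(u+\delta)+\tfrac14\qquad(|u|\le2). \]
Since $\mathsf n$ is integer valued, \eqref{Fclose} gives $\mathsf n_B(u-\delta)\le\mathsf n_S(u+\delta)$, and the same with $B$ and $S$ exchanged. Finally, $\xi_l\le u$ is equivalent to $\mathsf n(u)\ge1-l$. This proves the claim.
\end{proof}

Let $Q\ge L_0$ and $L>Q$. We apply the proposition to $e^{-u}B$ for all integers $|u|\le2Q^3+2$, with $K=3Q^5$ and $\delta=1/Q$. Call $S=B_{[L]}$ \emph{regular} if its logarithmic spectrum is within distance $1$ of one which satisfies the bounds of Lemma \ref{apriori}. We get
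\begin{equation}\label{window}
 \PP\Bigl(S\text{ is regular and }\max_{|l|\le Q}|\xi_l(B)-\xi_l(S)|>2/Q\Bigr)\le CQ^{147}L^{-1/2}.
\end{equation}

\begin{cor}\label{limit}
Let $a_n\to a$ and $b_n\to b$ in $\mathbb N\cup\{\infty\}$, and let $t_n\to t\in\,]0,\infty[$. Then the finite-dimensional distributions of $(\xi_l(B^{a_n,b_n}(t_n)))_l$ converge. The limit $\Lambda^{a,b}(t)$ depends only on $a,b,t$ and $\beta$.
\end{cor}
\begin{proof}
For fixed $L$, the blocks $B^{a_n,b_n}(t_n)_{[L]}$ converge in law by \eqref{BMblock}, and the limit depends only on $a,b,t,\beta$ and $L$. Take first $Q$ and then $L$ large in Lemma \ref{apriori} and \eqref{window}. This shows that each finite-dimensional law forms a Cauchy sequence in the Prokhorov metric, whose limit is determined by the limits of the blocks.
\end{proof}

\subsection{Stability of the time increment}\label{sTime}

For a single factor we need errors which are small relative to $\tau$, however small $\tau$ may be.

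\begin{lmm}\label{stable}
Let $B$ be invariant and marked, with fixed spectrum, $b\ge L_0$ and $0<\tau\le1/L_0$. After a lower step,
\[ \tilde\tau=\tau(1+\chi),\qquad \log\tilde\rho=\log\rho+\sqrt\tau\,\chi', \]
where $|\chi|\le C$, $\ \|\chi\|_r+\|\chi'\|_r\le C/b$ and $|\E\chi|+|\E\chi'|\le Cb^{-3/2}$.
\end{lmm}
\begin{proof}
Let $s_0$ solve $\sum z_i=a$, and write $s=s_0e^v$. Consider the functions of $v$
\[ N=\sum z_i,\quad M=\sum y_i,\quad V=\sum y_iz_i,\quad w_i=y_i-\frac Mm,\quad
 D=\sum w_i^2=\frac1m\sum_{i<k}(y_i-y_k)^2. \]
Then $M'=-N'=V$ and $V+D=NM/m$. The first two derivatives of each of $y_i$, $z_i$, $y_iz_i$ and $y_i-y_k$ are bounded by a constant times the absolute value of that function. The same is therefore true of $N,M,V,D$. Quantities without an argument are evaluated at $v=0$. Thus $N=a$, $M=b$ and
\begin{equation}\label{tauD}
 \tau=\frac{mD}{abV},\qquad \tau V^2=\frac{DV}{D+V}\ge\frac12\min(D,V),\qquad \tau V\le1,\qquad D+V\le b.
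\end{equation}
From \eqref{step} and its derivative we find, for every $v$,
\begin{equation}\label{exact}
\begin{aligned}
 \tilde N&=N-\av z,& \tilde V&=V-2\av{yz}+\av y\av z,\\
 \tilde M&=M-\av y,& \tilde D&=D-2\bigl(\av{w^2}-\av w^2\bigr)-\tfrac m{m-1}\av w^2.
\end{aligned}
\end{equation}

\emph{The random averages.} Put $\av\phi_0=b^{-1}\sum y_i\phi_i$ and $\sigma(\phi)^2=b^{-2}\sum y_i^2(\phi_i-\av\phi_0)^2$. With $P=b^{-1}\sum\gamma_iy_i$ we have
\[ \av\phi-\av\phi_0=(bP)^{-1}\sum(\gamma_i-1)y_i(\phi_i-\av\phi_0). \]
Lemma \ref{weights} therefore gives
\begin{equation}\label{averages}
 \|\av\phi-\av\phi_0\|_r\le C\sigma(\phi),\qquad |\E\av\phi-\av\phi_0|\le Cb^{-1/2}\sigma(\phi).
\end{equation}
Here $\sigma(\phi)^2\le b^{-2}\sum y_i(\phi_i-c)^2$ for every constant $c$, and $\sigma(\phi)\le2\av\phi_0$ if $\phi\ge0$. We have $\av z_0=V/b$, $\av w_0=D/b$ and $\av{w^2}_0\le D/b$. Hence
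\[ \kappa:=\frac{\av z}V+\frac{\av{w^2}}D+\frac1b\quad\text{satisfies}\quad\|\kappa\|_r\le C/b. \]

There is also a deterministic bound. Put $\alpha=\tau+1/b$, so that $1/V=1/a+\alpha$ and $\sum z_i^2=aV\alpha$. If $a\alpha\le1$, then $\max z_i^2/V^2\le2\alpha$. Otherwise $1/V\le2\alpha$. In both cases $\av z/V\le2\sqrt\alpha$, which is small. In particular $\kappa\le2$.

\emph{The new value of $\tau$.} Since $\tilde N'=-\tilde V$ and $\tilde V(0)=V+O(\av z)$, the solution of $\tilde N(v_*)=a$ is
\[ v_*=-\frac{\av z}V\Bigl(1+O\Bigl(\frac{\av z}V\Bigr)\Bigr). \]
Between $0$ and $v_*$, the weights in $\av\cdot$ and the numbers $y_i$, $z_i$, $y_i-y_k$ change by factors $1+O(v_*)$. Write $\av{w^2}-\av w^2$ and $\av w$ as averages of $\frac12(y_i-y_k)^2$ and of $y_i-y_k$. We see that the correction $\tilde D-D$ in \eqref{exact} changes by
\[ O\bigl(|v_*|(\av{w^2}+D/m)\bigr)=O(\kappa^2D). \]
Likewise $\tilde V-V$ changes by $O(\kappa^2V)$, and $\tilde V(v_*)\ge V/2$. Inserting this into $\tilde\tau=(m-1)\tilde D(v_*)/(a(b-1)\tilde V(v_*))$ gives $\chi=\chi_1+O(\kappa^2)$, where
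\[ \chi_1=\frac1b-\frac1m+\frac{\av z}V\Bigl(\frac{V'}V-\frac{D'}D\Bigr)
 +\frac{2\av{yz}-\av y\av z}V-\frac{2\av{w^2}-\av w^2}D=O(\kappa). \]
Now $V'=V-2b\av{yz}_0$ and $D'=2aD/m-2b\av{w^2}_0$. So if each $\av\cdot$ is replaced by $\av\cdot_0$, then $\chi_1$ becomes
\[ \frac a{bm}+\frac V{b^2}-\frac{2a}{bm}+\frac D{b^2}=0. \]
By \eqref{averages}, this replacement changes the mean of each linear term by $O(b^{-3/2})$. The same holds for the two products, because $\sigma(y)\le b^{-1/2}$, $\sigma(w)\le\sqrt D/b$ and $D\le b$. This proves the claims on $\chi$.

\emph{The new value of $\rho$.} The function $R=\log(sN/M)$ has $R(0)=\log\rho$ and $R'=mD/(NM)$. By \eqref{exact},
\[ \tilde R(0)-R(0)=\Bigl(\frac{\av y}b-\frac{\av z}a\Bigr)(1+O(\kappa)). \]
Between $0$ and $v_*$ we have $\tilde R'=\tau V(1+O(\kappa))$, so $\tilde R(v_*)-\tilde R(0)=-\tau\av z(1+O(\kappa))$. The two leading terms add up to $\omega:=1/b-\av z/V$. Thus
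\[ \log(\tilde\rho/\rho)=\omega+O\bigl(\kappa(|\omega|+\tau\av z)\bigr). \]
The choices $c=0$ and $c=a/m$ give $\sigma(z)^2\le\min(V,D)/b^2$. By \eqref{tauD} and \eqref{averages},
\[ \|\omega\|_r\le C\sqrt\tau/b,\qquad |\E\omega|\le C\sqrt\tau\,b^{-3/2},\qquad
 \|\tau\av z\|_r\le C\tau V/b\le C\sqrt{\tau/b}. \]
H\"older's inequality now gives the claims on $\chi'$.
\end{proof}

\section{Radial limit theorems for matrix products as $p\to\infty$}\label{sMain}

In this section $p$, $j$ and the spectra of $A_1,\ldots,A_n$ may all depend on $n$. We use $t$ and $\varepsilon$ from \eqref{teps}, mark all $p\times p$ matrices by $(j,p-j)$, and write $\xi_l=\xi_l(Y^*Y)$.

\begin{trm}\label{main}
Assume that $\varepsilon\to0$, and that $j\to a$ and $p-j\to b$ in $\mathbb N\cup\{\infty\}$. Let $l$ range over the integers with $-a<l\le b$.

\noindent\textbf{CLT I:} If $t\to\infty$, then $(\mu_{j+l}-\mu_j)/t\to-l$, and the variables $(\xi_l-\mu_{j+l})/\sqrt t$ tend to independent $\mathcal N(0,2/\beta)$ variables.

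\noindent\textbf{CLT II:} If $t\to t_0\in\,]0,\infty[$, then $(\xi_l-\mu_j)_l$ tends to $\Lambda^{a,b}(t_0)$.

\noindent Convergence is in finite-dimensional distributions.
\end{trm}

In the setting of Theorem \ref{main0}, weak convergence gives $p\,\tau_j(A_k)\to\sigma^2$. So that theorem is a special case of this one.

We may assume that all $A_k$ are invertible. Indeed, if $A_k$ has rank $m<p$, concavity gives
\[ \tau_j(A_k)\ge\frac1{m-j}-\frac1{p-j}\ge\frac1{2(m-j)^2}. \]
So $m\ge j+(2\varepsilon)^{-1/2}$. By invariance, the rank of $Y$ is almost surely the least rank of a factor. For small $\varepsilon$, all eigenvalues which occur in Theorems \ref{main1} and \ref{main} are therefore positive. Replace $A_k$ by $A_k+\theta\mathbf 1$ and let $\theta\downarrow0$. The laws of these eigenvalues and the numbers $\tau_j$ converge. The relevant $\mu_i$ converge monotonically, and their limits are finite by Lemma \ref{pivot}. Thus Theorem \ref{main1} passes to the limit after a change of constants, and Theorem \ref{main} follows by choosing $\theta=\theta_n$ small enough.

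The proof now has three steps. We decompose the block of one factor, then compare the product of the blocks with Brownian motion, and finally return to the full matrix.

\begin{pro}\label{one}
Let $A\in\Pi_p$ be invariant and marked, with fixed spectrum. Let $L\ge L_0$, $p\ge2L$ and $\tau:=\tau(A)\le L^{-20}$. Let $q\in\,]L,2L]$ be the size of $S=A_{[L]}$, and write
\[ \log\bigl(S/\rho(A)\bigr)=h\mathbf 1+H,\qquad \tr H=0. \]
Then $\|h\|_4\le C\sqrt{\tau/L}$ and $\E|H|^4\le Cq^4\tau^2$. Moreover, $H$ is centered and has the covariance of $H_\circ(\tau')$ in size $q$, where $\tau'=\tau(1+O(L^{-1/2}))$.
\end{pro}
\begin{proof}
We may assume $\tau>0$ and $\rho(A)=1$. Follow the chain from $A$ to $S$, and stop it when the current value $\tau^{(i)}$ of $\tau$ exceeds $\sqrt\tau$. By Lemma \ref{stable}, $\E(1+\chi)^r\le1+Cb^{-3/2}$ in each step. Hence $\|\tau^{(i)}\|_r\le C\tau$ throughout the stopped chain. Burkholder's inequality gives, for its final values,
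\begin{equation}\label{end}
 \|\tau^{\rm end}-\tau\|_r\le C\tau/\sqrt L,\qquad \|\log\rho^{\rm end}\|_r\le C\sqrt{\tau/L}.
\end{equation}
Taking $r=20$ shows that the event $\mathcal E$ of being stopped has probability $O(\tau^{10})$.

Off $\mathcal E$, put $\tau_S=\tau(S)\le\sqrt\tau$, and use the notation of the proof of Lemma \ref{stable} for $S$. Let $x=a'/q\in[1/q,1-1/q]$. By \eqref{tau} and \eqref{tauD},
\[ V=qx(1-x)(1+O(q\tau_S)),\qquad D=qx(1-x)V\tau_S\le q^2\tau_S. \]
Since $z_i=x-w_i$, the eigenvalues of $\log(S/\rho(S))$ are
\[ \log\frac{z_i}{1-z_i}-\log\frac x{1-x}=-\frac{w_i}{x(1-x)}\bigl(1+O(q^2\sqrt{\tau_S})\bigr). \]
As $\sum w_i=0$, we conclude that off $\mathcal E$
\begin{equation}\label{good}
 |H|^2=q^2\tau_S(1+O(1/L)),\qquad h=\log\rho(S)+O(q^3\tau_S).
\end{equation}

To treat $\mathcal E$, note that the pivots of $S$ are pivots of $A$. By Lemma \ref{pivot}, each $\log d_i(S)$ is within $O(1)$ of a constant in $L^8$. By \eqref{end} and \eqref{good}, it lies in $[-1,1]$ with probability at least $1/2$. So $\|\log d_i(S)\|_8\le C$. The diagonal entries of $S$ have the law of $d_1(S)$, and those of $S^{-1}$ have the law of $1/d_q(S)$. Bounding the extreme eigenvalues by traces gives $\|\,|\log S|\,\|_8\le Cq$. Thus $\mathcal E$ contributes $O(\tau^4)$ to the second and fourth moments of $|\log S|$.

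The moment bounds follow, together with $\E|H|^2=q^2\tau(1+O(L^{-1/2}))$. Unitary conjugation acts irreducibly on the traceless Hermitian matrices, which form a space of dimension $(q-1)(1+\beta q/2)$. Since $H$ is invariant, it is centered and its covariance is a multiple of the identity. The multiple is $\frac2\beta\tau(1+O(L^{-1/2}))$.
\end{proof}

\begin{pro}\label{clt}
Let $H_1,\ldots,H_n$ be independent, invariant, traceless Hermitian $q\times q$ matrices. Assume that $H_k$ has the covariance of $H_\circ(\tau_k')$, that $\E|H_k|^4\le Cq^4\tau_k'^2$, and that $\tau_k'\le2\varepsilon$ with $\varepsilon$ small. Then, with $t'=\sum\tau_k'$,
\[ W\bigl(e^{H_1}*\cdots*e^{H_n},B^q_\circ(t')\bigr)\le Cq^3(1+t')\varepsilon^{1/18}. \]
\end{pro}
\begin{proof}
For Hermitian $G,H$, the operator norm of $\log(e^{G/2}e^He^{G/2})-G-H$ is at most $C(|G|+|H|)^3$. For small arguments this is Taylor's formula, in which the quadratic terms cancel. For the others it holds because both $G+H$ and the logarithm have operator norm at most $|G|+|H|$. Hence, for independent invariant $G,H$,
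\begin{equation}\label{strang}
 W(e^G*e^H,e^{G+H})\le C\,\E(|G|+|H|)^3.
\end{equation}

For an interval $J$ of indices let $H_J=\sum_{k\in J}H_k$ and $t_J=\sum_{k\in J}\tau_k'$. Let $P_J$ be the radial product of the $e^{H_k}$, $k\in J$. By independence, $\E|H_J|^4\le Cq^4t_J^2$. We claim that
\begin{equation}\label{merge}
 W(P_J,e^{H_J})\le C_1q^3t_J^{3/2}.
\end{equation}
Split $J$ into one index and two intervals, each of total time at most $t_J/2$. By induction on the length of $J$, Lemma \ref{contract} and two applications of \eqref{strang}, the left side is at most $2C_1q^3(t_J/2)^{3/2}+Cq^3t_J^{3/2}$. This proves \eqref{merge} for large $C_1$.

Apply the same argument to $N$ equal Brownian increments and let $N\to\infty$. Since $W$ is lower semicontinuous, we get for all $u>0$
\begin{equation}\label{mergeBM}
 W(B^q_\circ(u),e^{H_\circ(u)})+W(B^q(u),e^{H(u)})\le Cq^3u^{3/2}.
\end{equation}

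Next let $t_J\le1$, and let $f$ be $1$-Lipschitz for $|\cdot|$. Smoothing $f$ with a Gaussian kernel of width $\eta$ changes it by $O(q\eta)$ and makes its third directional derivatives $O(\eta^{-2})$. Replacing the $H_k$ one by one by Gaussian matrices with the same covariance gives
\[ |\E f(H_J)-\E f(H_\circ(t_J))|\le Cq\eta+C\eta^{-2}q^3\sqrt\varepsilon. \]
Take $\eta=\varepsilon^{1/6}$. Kantorovich duality and Weyl's inequality yield $W(e^{H_J},e^{H_\circ(t_J)})\le Cq^3\varepsilon^{1/6}$.

Finally, divide $\{1,\ldots,n\}$ into at most $1+t'\varepsilon^{-1/9}$ intervals with $t_J\le2\varepsilon^{1/9}$. For each of them we have shown $W(P_J,B^q_\circ(t_J))\le Cq^3\varepsilon^{1/6}$. Lemma \ref{contract} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
We may assume that $Q$ is large, and hence that $\varepsilon$ is small. Put
\[ L=\lfloor\varepsilon^{-1/200}\rfloor,\qquad \ell=\lfloor L^{1/20}\rfloor, \]
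and choose $c_0$ so small that $Q^{148}\le\sqrt\ell$. Let $B=e^{-\mu_j}Y^*Y$ and $B'=B^{j,p-j}(t)$. By \eqref{mult} and \eqref{BMblock},
\begin{equation}\label{centered}
 \E\log d_j(B)=\E\log d_j(B')=0.
\end{equation}

Apply Proposition \ref{one} to each $A_k$. By \eqref{mult}, $B_{[L]}$ is in law a constant multiple of
\[ e^{\sum_k(h_k-\E h_k)}\;e^{H_1}*\cdots*e^{H_n}. \]
The scalar exponent has variance $O(t/L)$. So does the scalar exponent $\tr H(t')/q$ of $B^q(t')$, where $t'=t(1+O(L^{-1/2}))$. By Proposition \ref{clt}, a constant multiple of $B_{[L]}$ has $W$-distance at most
\[ Cq^3(1+t)\varepsilon^{1/18}+C\sqrt{t/L}\le CQL^{-1/2} \]
from $B^q(t')$.

Now pass to the block of level $\ell$, whose size is $q'\le2\ell$. By Lemmas \ref{contract} and \ref{BM}, a constant multiple of $B_{[\ell]}$ is within $CQL^{-1/2}$ of $B^{q'}(t')$. Since $|t-t'|\le1$, Lemma \ref{contract} and \eqref{mergeBM} give
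\[ W(B^{q'}(t'),B^{q'}(t))\le W(B^{q'}(|t-t'|),\mathbf 1)\le C\ell^3|t-t'|^{1/2}\le CQL^{-1/10}. \]
Thus $W(e^uB_{[\ell]},B'_{[\ell]})\le CQL^{-1/10}$ for some constant $u$. A pivot is a block, so \eqref{centered} and Lemma \ref{contract} give the same bound for $|u|$. Therefore
\[ W(B_{[\ell]},B'_{[\ell]})\le CQL^{-1/10}\le CQ^{-2}. \]

By Markov's inequality, the two blocks can be coupled so that their logarithmic spectra differ by at most $1/Q$, with probability at least $1-C/Q$. Extend the coupling to $Y$ and $B'$ by their conditional laws. By \eqref{BMblock} and Lemma \ref{apriori}, both blocks are regular with probability at least $1-C/Q$. Apply \eqref{window}, with $\ell$ in place of $L$, to $B$ and to $B'$. Since $Q^{147}\ell^{-1/2}\le1/Q$, we obtain
\[ \PP\Bigl(\max_{|l|\le Q}|\xi_l(B)-\xi_l(B')|>5/Q\Bigr)\le C/Q. \]
This is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
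CLT II follows from Theorem \ref{main1} with $Q=\varepsilon^{-c_0}$ and from Corollary \ref{limit}.

For CLT I, fix a large $L$. For a Hermitian $q\times q$ matrix $H$ we have $|\log d_i(e^H)|\le|H|$. Expanding the Schur complement gives
\[ \log d_i(e^H)=H_{ii}+\frac12\sum_{k>i}|H_{ik}|^2-\frac12\sum_{k<i}|H_{ik}|^2+O_q(|H|^3). \]
Let $A$ be one of the factors and $\tau=\tau_j(A)$. For indices in its block, Proposition \ref{one} yields
\begin{align*}
 \E\log d_i(A)-\E\log d_{i+1}(A)&=\tau\bigl(1+O(L^{-1/2})\bigr)+O_L(\tau^{3/2}),\\
 \operatorname{Cov}\bigl(\log d_i(A),\log d_{i'}(A)\bigr)&=\tfrac2\beta\tau\bigl(\delta_{ii'}+O(L^{-1/2})\bigr)+O_L(\tau^{3/2}).
\end{align*}
The fourth central moments are $O_L(\tau^2)$. Sum over the factors and divide by $t$. The left sides do not depend on $L$, so we may let $n\to\infty$ and then $L\to\infty$. This gives $(\mu_{j+l}-\mu_j)/t\to-l$. By \eqref{mult} and Lyapunov's central limit theorem, the variables $(\log d_{j+l}(Y^*Y)-\mu_{j+l})/\sqrt t$ tend to independent $\mathcal N(0,2/\beta)$ variables.

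It remains to replace pivots by eigenvalues. Write $g_i=g_i(Y^*Y)$, with $g_0=\infty$ and $g_{p+1}=0$. By Lemma \ref{pivot}, for fixed $l$ the difference
\[ \log\frac{j\,g_{j+l}}{p-j}-\log d_{j+l}(Y^*Y) \]
is bounded in probability. Since $t/\sqrt t\to\infty$, the ratios $g_{i-1}/g_i$ and $g_i/g_{i+1}$ tend to infinity in probability for $i=j+l$.

If $g_k\ge4s\ge16g_{k+1}$, then on the circle $|z|=1/s$ the term $e_kz^k$ dominates the sum of all other terms of $\prod_i(1+\lambda_iz)$. By Rouch\'e's theorem, exactly $k$ eigenvalues exceed $s$. Apply this with $(k,s)=(i,g_i/4)$ and with $(k,s)=(i-1,4g_i)$. It follows that $g_i/4\le\lambda_i\le4g_i$ with probability tending to one. Hence $\xi_l-\log d_{j+l}(Y^*Y)$ is bounded in probability, and CLT I follows.
\end{proof}

\end{document}
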